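\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bp}{\bar\psi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title{H\"older matrix potentials have piecewise analytic pressure\\ and exponentially mixing equilibrium states}
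\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Almost additive and asymptotically additive sequences are known to be equivalent to additive potentials. The sequences that gave rise to the non-additive thermodynamic formalism, the logarithms of norms of matrix products, are in general only sub-additive, and no such equivalence holds for them. We show that they nevertheless behave locally like finitely many H\"older potentials. Let $A$ be any H\"older matrix cocycle over a subshift of finite type. As a function of $t>0$ and of the H\"older potential $\psi$, the pressure of $t\log\|A^n\|+S_n\psi$ is, near each point, the maximum of finitely many real-analytic functions, one for each ergodic equilibrium state. Each of these states mixes exponentially up to a period. No fiber-bunching, irreducibility, proximality or invertibility is assumed. In particular, phase transitions in $t$ are isolated, and the pressure is analytic wherever the equilibrium state is unique. As a corollary, Falconer's pressure is piecewise analytic on $(0,2)$ for every $C^{1+\alpha}$ repeller on a surface.
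\end{abstract}

\section{Introduction}

Let $X\subset\cA^\zz$ be a subshift of finite type over a finite alphabet $\cA$, and let $T$ be the left shift. Transitivity is not required, and one-sided shifts are covered through their natural extension. We write $\cP_T(X)$ for the set of invariant Borel probability measures, $h_T(\mu)$ for the entropy, and $C^\alpha(X)$ for the Banach space of real H\"older functions with a fixed exponent $\alpha>0$.

For H\"older potentials on a mixing subshift of finite type, the additive theory is complete: the pressure is analytic, and the equilibrium state is unique and mixes exponentially \cite{Bowen,Ruelle}. Cuneo \cite{Cuneo} proved that every almost additive or asymptotically additive sequence has the pressure and the equilibrium states of a continuous potential. The sequences that motivated the non-additive formalism \cite{Falconer} usually lie outside these two classes. They are built from a H\"older map $A:X\to M_d(\rr)$ and its products $A^n(x)=A(T^{n-1}x)\cdots A(x)$ by setting
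\begin{equation}\label{eq:fn}
f_n=t\log\|A^n\|+S_n\psi,\qquad t>0,\quad \psi\in C^\alpha(X),
\end{equation}
where $S_n\psi=\sum_{k<n}\psi\circ T^k$. Our aim is to find out how much of the additive theory survives for \eqref{eq:fn}.

\begin{definition}
The \emph{top Lyapunov exponent} of $\mu\in\cP_T(X)$ is $\lambda(A,\mu)=\lim_n\frac1n\int\log\|A^n\|\dd\mu$, and the \emph{pressure} of \eqref{eq:fn} is
\[
P(t,\psi)=\sup_{\mu\in\cP_T(X)}\Big(h_T(\mu)+t\lambda(A,\mu)+\int\psi\dd\mu\Big).
\]
The expression in brackets is the \emph{free energy} of $\mu$. Its maximizers are the \emph{equilibrium states}.
\end{definition}

We always assume that $\lambda(A,\mu)>-\infty$ for some $\mu$, which is automatic for invertible matrices.

\begin{definition}\label{def:mix}
A measure $\mu\in\cP_T(X)$ is \emph{exponentially mixing up to a period} if $\mu=\frac1\ell\sum_{j<\ell}T^j_*\mu_0$ for some $\ell\ge1$ and some $T^\ell$-invariant probability measure $\mu_0$ with the following property. There are $C>0$ and $\kappa<1$ such that, for any two finite intervals $I,I'\subset\zz$ at distance $n$ from each other,
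\[
\sum_{E,E'}|\mu_0(E\cap E')-\mu_0(E)\mu_0(E')|\le C\kappa^n,
\]
where $E$ and $E'$ run over the cylinders based on $I$ and on $I'$.
\end{definition}

This is the weak Bernoulli property with an exponential rate, and it gives exponential decay of correlations for H\"older observables. We can now state our main result.

\begin{theorem}\label{th:main}
Let $A:X\to M_d(\rr)$ be H\"older continuous, let $t_0>0$ and let $\psi_0\in C^\alpha(X)$. There are real-analytic functions $P_1,\dots,P_J$ on a neighborhood of $(t_0,\psi_0)$ in $\rr\times C^\alpha(X)$, all equal to $P$ at $(t_0,\psi_0)$, such that:
\begin{enumerate}
\item[(i)] $P=\max(P_1,\dots,P_J)$ on this neighborhood;
\item[(ii)] there are exactly $J$ ergodic equilibrium states $\mu_1,\dots,\mu_J$ at $(t_0,\psi_0)$, and the derivative of $P_j$ at this point is $(\tau,\chi)\mapsto\tau\lambda(A,\mu_j)+\int\chi\dd\mu_j$;
\item[(iii)] each $\mu_j$ is exponentially mixing up to a period.
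\end{enumerate}
\end{theorem}

The only possible singularities of the pressure are thus crossings of analytic branches, and they occur exactly where several phases coexist. Neither the maximum nor the period can be removed, even for $SL(2,\rr)$-valued cocycles over a full shift (Section~\ref{sec:example}).

The earlier results on analyticity and mixing rates for general $t$ assume that $A$ is dominated, locally constant or fiber-bunched, in the last two cases together with algebraic or genericity conditions. For an arbitrary H\"older cocycle there are no holonomies, and $\|A^n\|$ need not have bounded distortion on cylinders. We get around this by trading the cocycle for a \emph{locally constant} cocycle of operators on a Banach space. We then show that only finitely many irreducible pieces of this cocycle and of its exterior analogues matter near a given parameter, and we prove a Ruelle--Perron--Frobenius theorem for each piece.

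Section~\ref{sec:proof} contains the proof, most of which is carried out for general families of operators. Section~\ref{sec:lit} places the theorem among the known results and credits the ideas that we borrow. Section~\ref{sec:cons} treats phase transitions, non-conformal repellers and an example, and ends with a case that we leave open.

\section{Proof of the main result}\label{sec:proof}

Until Section~\ref{sec:end} we work on the full shift $\cA^\zz=X^-\times X^+$ and write $x=x^-.x^+$, where $x^+=x_0x_1\cdots$. We fix $\rho\in(0,1)$. Two points of $X^-$ (of $X^+$) are at distance $\rho^k$ if their longest common suffix (prefix) has length $k$. The letter $C$ denotes constants that may change from line to line.

\subsection{Families of operators}

For $\psi\in\Lip(X^-)$ and a word $w=a_1\cdots a_n$, let $\psi_w(u)=\sum_{j=1}^n\psi(ua_1\cdots a_j)$ and $\bp(w)=\max_u\psi_w(u)$. The Lipschitz constant of $\psi_w$ is bounded uniformly in $w$, and hence so is $\bp(w)-\psi_w(u)$. If $\varphi\ge0$ is a sub-multiplicative function of words, we put
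\[
\lambda(\varphi,\mu)=\lim_n\frac1n\int\log\varphi(x_0\cdots x_{n-1})\dd\mu,\qquad
P(\varphi,\psi)=\lim_n\frac1n\log\sum_{|w|=n}e^{\bp(w)}\varphi(w).
\]
Both limits are infima. The sub-additive variational principle \cite{CFH} states that
\begin{equation}\label{eq:VP}
P(\varphi,\psi)=\sup_\mu\Big(h_T(\mu)+\lambda(\varphi,\mu)+\int\psi\dd\mu\Big),
\end{equation}
where the value $-\infty$ is allowed, and where $\mu$ runs over the invariant measures or just the ergodic ones.

A \emph{family} $K=(K_a)_{a\in\cA}$ consists of bounded operators on a real Banach space $B$. We set $K_w=K_{a_n}\cdots K_{a_1}$, and we abbreviate $pw=K_wp$ for $p\in B$ and $wq=q\circ K_w$ for $q\in B^*$. The operator $q(\cdot)p$ is written $p\otimes q$. For an operator $S$, let $\vol_0(S)=1$ and
\[
\vol_m(S)=\sup\big\{|\det(q_j(Sp_i))_{i,j\le m}| : \|p_i\|\le1,\ \|q_j\|\le1\big\},
\]
so that $\vol_1(S)=\|S\|$. We have
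\begin{equation}\label{eq:vol}
\vol_m(SS')\le\vol_m(S)\vol_m(S'),\qquad
\vol_m(S)\le C_m\|S\|^{m-1}\|S-R\|\quad\text{if }\operatorname{rank}R<m.
\end{equation}
For the first bound, expand the vectors $S'p_i$ in an Auerbach basis of their span. For the second, replace one $p_i$ by a combination $\sum c_ip_i\in\ker R$ with $\max|c_i|=1$. A subspace $Q\subset B^*$ is \emph{norming} if $\|p\|=\sup\{q(p):q\in Q,\|q\|\le1\}$ for all $p$.

\begin{lemma}\label{lem:cross}
Let $V\subset B$ be a dense subspace and $Q\subset B^*$ a norming subspace. If $\vol_j(S)>0$, there is a linear combination $R$ of operators $Sp\otimes S^*q$, with $p\in V$ and $q\in Q$, which has rank $j$ and satisfies
\[
\|S-R\|\le2\vol_{j+1}(S)/\vol_j(S).
\]
For every $m\ge1$, some $j<m$ makes the right-hand side at most $2\vol_m(S)^{1/m}$.
\end{lemma}

\begin{proof}
By multilinearity, the supremum defining $\vol_j$ can be taken over $V$ and $Q$. Choose $p_a\in V$ and $q_b\in Q$ of norm at most one such that $G_{ba}=q_b(Sp_a)$ has $|\det G|\ge\frac12\vol_j(S)$. Let $R=\sum_{a,b}(G^{-1})_{ab}\,Sp_a\otimes S^*q_b$. Adding one more vector $p$ and one more functional $q$ gives the determinant $\det G\cdot q((S-R)p)$, which proves the bound. If $\vol_m(S)>0$, the $m$ successive ratios have product $\vol_m(S)$. Otherwise, take $j=\operatorname{rank}S$.
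\end{proof}

\begin{definition}
An \emph{anchor} of $K$ is a projection $p_0\otimes q_0$, with $\|p_0\|=q_0(p_0)=1$, which is a norm limit of operators $c_jK_{g_j}$, where $c_j\in\rr$ and $|g_j|\to\infty$. We attach to it the spaces
\[
V=\operatorname{span}\{p_0w\},\qquad Q=\operatorname{span}\{wq_0\},
\]
where $w$ runs over all words, including the empty one. The family is \emph{minimal} if it has an anchor for which $V$ is dense and $Q$ is norming.
\end{definition}

\subsection{A Ruelle--Perron--Frobenius theorem}

Write $P_K(t,\psi)=P(\|K\|^t,\psi)$. By \eqref{eq:VP}, if this function is finite at one point of $(0,\infty)\times\Lip(X^-)$, then it is finite, convex and continuous there. We say that $K$ has a \emph{gap} at $(t,\psi)$ if, for some $m$,
\begin{equation}\label{eq:gap}
P(\vol_m(K)^{t/m},\psi)<P_K(t,\psi).
\end{equation}
This is an open condition, since the left-hand side is upper semicontinuous.

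\begin{theorem}\label{th:RPF}
Let $K$ be a minimal family with a gap at $(t,\psi)$. Then:
\begin{enumerate}
\item[(a)] $P_K$ is real-analytic near $(t,\psi)$.
\item[(b)] For $\varphi=\|K\|^t$, the supremum in \eqref{eq:VP} is attained by a single invariant measure $\mu$, which is ergodic and exponentially mixing up to a period.
\item[(c)] Let $\Phi(w)=e^{\bp(w)-|w|P_K(t,\psi)}\|K_w\|^t$. Then $\mu[w]\le C\Phi(w)$. Moreover, for all $p\in V$, $q\in Q$ and $\eta>0$ there is $C'$ such that, for all $w$,
\[
e^{\bp(w)-|w|P_K(t,\psi)}|q(pw)|^t\le C'\mu[w]+\eta\,\Phi(w).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We subtract a constant from $\psi$ so that $P_K(t,\psi)=0$. Then $Z_n=\sum_{|w|=n}\Phi(w)\ge1$. Lemma~\ref{lem:cross} gives, for each word $v$, a finite sum $R_v$ of operators $p\otimes q$ with $p\in V$ and $q\in Q$, such that $\|R_v\|\le C\|K_v\|$ and, by \eqref{eq:gap},
\[
E_N=\sum_{|v|=N}e^{\bp(v)}\|K_v-R_v\|^t\longrightarrow0 .
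\]
We shall use $(a+b)^t\le2^t(a^t+b^t)$ without comment.

Fix $0<\beta<\min(1,t/2)$. Let $\cH$ be the Banach space of bounded, $\beta$-H\"older, complex functions $\phi(u,p)$ on $X^-\times\{\|p\|=1\}$ that are even in $p$. We extend them to $X^-\times B$ by $\phi(u,cp)=|c|^t\phi(u,p)$. The extension is $\beta$-H\"older on $X^-\times\{\|p\|\le1\}$, with constant at most $C\|\phi\|_\cH$. Examples are $\one(u,p)=\|p\|^t$ and $|q|^t(u,p)=|q(p)|^t$. Define
\[
L_w\phi(u,p)=e^{\psi_w(u)}\phi(uw,pw),\qquad L=\sum_{a\in\cA}L_a .
\]
Then $L_{vw}=L_vL_w$ and $\|L_w\|\le C\Phi(w)$. Splitting $K_v$ into $R_v$ and $K_v-R_v$, we find finite sets $F_N\subset V$ and $F_N'\subset Q$ such that, for all $n$ and $u$,
\begin{align}
Z_{n+N}&\le2^tE_NZ_n+C_N\sum_{p\in F_N}L^n\one(u,p),\label{eq:F1}\\
L^N\one&\le2^tE_N\one+C_N\sum_{q\in F'_N}|q|^t.\label{eq:F2}
\end{align}
We fix $N_0$ with $2^tE_{N_0}\le\frac14$.

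\step{Step 1: an eigenfunction.} For $\sigma>0$ let $Z(\sigma)=\sum_ne^{-\sigma n}Z_n$, which is finite and tends to infinity as $\sigma\to0$. The functions $Z(\sigma)^{-1}\sum_ne^{-\sigma n}L^n\one$ are bounded in $\cH$, and $B$ is separable. Along a sequence $\sigma\to0$ they therefore converge pointwise to some $H\in\cH$, with $LH=H$ and $0\le H\le\one$. Multiplying \eqref{eq:F1} for $N=N_0$ by $e^{-\sigma n}$ and summing over $n$ shows that $H\ne0$.

The function $H$ inherits from $L^n\one$ the bounds
\[
H(u,p)\le CH(u',p),\qquad H(u,p+p')\le2^t\big(H(u,p)+H(u,p')\big).
\]
If $H(u,p_0)=0$ for some $u$, then $L_wH\le H$ forces $H$ to vanish at every $p_0w$, hence on $V$, hence everywhere. Thus $H(u,p_0)>0$ for all $u$.

\step{Step 2: the partition function is bounded.} Passing to a subsequence of the words $g_j$, we may assume that $ug_j\to u_0\in X^-$ uniformly in $u$. Let $\omega_0=(u_0,p_0)$. Fix a word $v$, and put $q=vq_0$ and $\gamma_j(u)=|c_j|^{-t}e^{\psi_{vg_j}(u)}$. Each $\gamma_j$ has a positive minimum. Since $c_j\,pvg_j\to q(p)p_0$ uniformly on the unit ball, there are $\eta_j\to0$ such that
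\begin{equation}\label{eq:anchor}
\big|\gamma_j^{-1}L_{vg_j}\phi-\phi(\omega_0)|q|^t\big|\le\eta_j\|\phi\|_\cH\,\one,\qquad\phi\in\cH .
\end{equation}
Take $\phi=H$ and use $L_{vg_j}H\le H$. This gives, first for $q=vq_0$ and then for all $q\in Q$,
\begin{equation}\label{eq:Ehr}
|q|^t\le C_{q,\eta}H+\eta\one\qquad\text{for every }\eta>0 .
\end{equation}
Now \eqref{eq:F2} yields $L^{N_0}\one\le\frac12\one+CH$, and by iteration
\begin{equation}\label{eq:iter}
L^{jN_0}\one\le2^{-j}\one+2CH .
\end{equation}
Hence $L^n\one\le C\one$ for all $n$, and \eqref{eq:F1} shows that $\sup_nZ_n<\infty$. In particular $L$ is power-bounded on $\cH$. We also obtain, with $C$ independent of $N$ and $w$,
\begin{equation}\label{eq:two}
\sum_{|v|=|v'|=N}e^{\bp(v)+\bp(v')}\|K_{vwv'}-R_{v'}K_wR_v\|^t\le CE_N\|K_w\|^t .
\end{equation}

\step{Step 3: a martingale.} Let $\phi\in\cH$ be real, with $L\phi=\phi$. By \eqref{eq:iter}, $|\phi|\le CH$. Fix $u\in X^-$ and $p_1,\dots,p_k\in B$. The numbers $\sum_iL_wH(u,p_i)$ are the cylinder weights of a finite measure on $X^+$, for which
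\[
M(w)=\frac{L_w\phi(u,p_1)}{\sum_iL_wH(u,p_i)}\qquad(\text{with }0/0=0)
\]
is a bounded martingale. It converges in $L^1$. So for fixed $v$ and $j$,
\[
\lim_{n\to\infty}\sum_{|w|=n}\Big|L_{wvg_j}\phi(u,p_1)-M(w)\sum_iL_{wvg_j}H(u,p_i)\Big|=0 .
\]
Divide each term by $\gamma_j(uw)$ and apply \eqref{eq:anchor} at the points $(uw,p_iw)$. The total error is at most $C\eta_jZ_n$. Since $j$ is arbitrary, we conclude that for $q=vq_0$,
\begin{equation}\label{eq:mart}
\lim_{n\to\infty}\sum_{|w|=n}e^{\bp(w)}\Big|\phi(\omega_0)|q(p_1w)|^t-M(w)H(\omega_0)\sum_i|q(p_iw)|^t\Big|=0 .
\end{equation}
Note that $M$ does not depend on $q$.

\step{Step 4: most products are close to rank one.} We claim that
\begin{equation}\label{eq:pur}
D_n=\sum_{|w|=n}e^{\bp(w)}\vol_2(K_w)^{t/2}\longrightarrow0 .
\end{equation}
Let $p_1,p_2\in B$, $p_3=p_1+p_2$, $q=vq_0$ and $q'=v'q_0$. For $K_w\ne0$, put $a_i=q(p_iw)/\|K_w\|$ and $a_i'=q'(p_iw)/\|K_w\|$. Apply \eqref{eq:mart} to $\phi=H$, with each of the three vectors in turn in the role of $p_1$. We get numbers $M_i=M_i(w)\in[0,1]$ such that $\sum_{|w|=n}\Phi(w)\Delta\to0$, where
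\[
\Delta=\sum_i\Big||a_i|^t-M_i\sum_l|a_l|^t\Big|+\sum_i\Big||a'_i|^t-M_i\sum_l|a'_l|^t\Big| .
\]
If $\Delta=0$, the triples $(|a_1|,|a_2|,|a_1+a_2|)$ and $(|a'_1|,|a'_2|,|a'_1+a'_2|)$ are proportional, and squaring shows that $a_1a_2'=a_2a_1'$. All the variables range over a compact set. Hence $|a_1a_2'-a_2a_1'|^{t/2}\le\eta+C_\eta\Delta$ for every $\eta>0$. As $Z_n$ is bounded,
\[
\lim_{n\to\infty}\sum_{|w|=n}e^{\bp(w)}\big|q(p_1w)q'(p_2w)-q(p_2w)q'(p_1w)\big|^{t/2}=0 .
\]
By bilinearity, this holds for all $q,q'\in Q$. For any words $v,v'$, the quantity $\vol_2(R_{v'}K_wR_v)$ is bounded by a constant times a finite sum of such determinants, so
\[
\lim_{n\to\infty}\sum_{|w|=n}e^{\bp(w)}\vol_2(R_{v'}K_wR_v)^{t/2}=0 .
\]
Finally, $\vol_2(S)\le\vol_2(S')+2(\|S\|+\|S'\|)\|S-S'\|$. Taking $S=K_{vwv'}$ and $S'=R_{v'}K_wR_v$, and using \eqref{eq:two} with the Cauchy--Schwarz inequality, we get $\limsup_nD_{n+2N}\le CE_N^{1/2}$. This proves \eqref{eq:pur}.

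\step{Step 5: quasi-compactness.} Let $|w|=n$ and $K_w\ne0$. Put $S=K_w/\|K_w\|$ and $\delta=\delta(w)=\vol_2(S)$, and write $\hat z=z/\|z\|$. For $z=Sp\ne0$ and $z'=Sp'\ne0$,
\begin{equation}\label{eq:angle}
\min_\pm\|\hat z\pm\hat z'\|\le\frac{2\delta\,\|p\|\min(\|p'\|,\|p'-p\|)}{\|z\|\,\|z'\|}.
\end{equation}
Indeed, if $q(\hat z')=\|q\|=1$, then $\|\hat z-q(\hat z)\hat z'\|$ is a supremum of $2\times2$ determinants and is at most half of the right-hand side. It also bounds $1-|q(\hat z)|$.

Choose $z_*$ in the image of the unit sphere under $S$ with $\|z_*\|\ge\frac12$. For $\|\phi\|_\cH\le1$, let $\phi_0=\phi-\phi(u_0w,\hat z_*)\one$. Consider unit vectors $p,p'$ with $\|z\|\ge\|z'\|$. By \eqref{eq:angle},
\[
|\phi_0(uw,\hat z)|\le C(\rho^n+\delta)^\beta\|z\|^{-\beta},\qquad
|\phi_0(uw,\hat z)-\phi_0(uw,\hat z')|\le C\delta^\beta\|p-p'\|^\beta\|z'\|^{-2\beta}.
\]
Moreover $\|z\|^t-\|z'\|^t\le C\|z\|^{t-\beta}\|p-p'\|^\beta$, and the map $u\mapsto uw$ contracts by $\rho^n$. Since $t>2\beta$, the function $(u,p)\mapsto\phi_0(uw,Sp)=\|z\|^t\phi_0(uw,\hat z)$ has norm at most $C(\rho^n+\delta)^\beta$ in $\cH$.

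Thus $L_w$ is within $C\Phi(w)(\rho^n+\delta(w))^\beta$ of the rank-one operator $\phi\mapsto\phi(u_0w,\hat z_*)L_w\one$. By H\"older's inequality,
\[
\sum_{|w|=n}\Phi(w)\delta(w)^\beta\le Z_n^{1-2\beta/t}D_n^{2\beta/t}\longrightarrow0 .
\]
So the distance from $L^n$ to the finite-rank operators tends to zero, and the essential spectral radius of $L$ is less than one. As $L$ is power-bounded, there are $\kappa<1$ and finitely many eigenvalues $\zeta$ of modulus one, with spectral projections $\Pi_\zeta$, such that
\begin{equation}\label{eq:spec}
L^n=\sum_\zeta\zeta^n\Pi_\zeta+O(\kappa^n).
\end{equation}

\step{Step 6: simplicity and analyticity.} Let $\phi$ be real, with $L\phi=\phi$ and $\phi(\omega_0)=0$, and fix $(u,p)$. By \eqref{eq:mart} with $k=1$,
\[
\sum_{|w|=n}e^{\bp(w)}|M(w)|\,|q(pw)|^t\longrightarrow0
\]
for $q=vq_0$, and hence for all $q\in Q$. Now $\phi(u,p)=\sum_{|w|=n}M(w)L_wH(u,p)$, and $H\le L^N\one$. Inserting \eqref{eq:F2} and letting $n\to\infty$ gives $|\phi(u,p)|\le CE_N$ for every $N$. So $\phi=0$. The eigenvalue $1$ is therefore simple, and $\Pi_1\phi=\nu(\phi)H$ for a functional $\nu$ with $\nu(H)=1$ and $\nu\circ L=\nu$. This functional is positive, because $\Pi_1$ is the Ces\`aro limit of $L^n$.

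For complex $(t',\psi')$ near $(t,\psi)$, consider on the fixed space $\cH$ the operator
\[
\phi\longmapsto\sum_ae^{\psi'(ua)}\|pa\|^{t'}\phi(ua,\widehat{pa}),\qquad\|p\|=1,
\]
where the terms with $pa=0$ are omitted. These operators are locally uniformly bounded. They depend holomorphically on $(t',\psi')$ when tested against point evaluations and difference quotients, and hence in norm. By perturbation theory \cite{Kato}, their spectrum in a small disc around $1$ consists of one eigenvalue, which is holomorphic in $(t',\psi')$. For real parameters the gap persists, so Step~1 shows that $e^{P_K(t',\psi')}$ is an eigenvalue. It lies in the disc by continuity. This proves (a).

\step{Step 7: the equilibrium state.} The formula $\mu[w]=\nu(L_wH)$ defines an invariant probability measure, and $\mu[w]\le C\Phi(w)$. Taking logarithms and integrating, we see that $\mu$ attains the supremum in \eqref{eq:VP}. Any maximizer is a tangent functional to $P_K(t,\cdot)$ at $\psi$, so (a) implies uniqueness.

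We have $\mu([v]\cap T^{-|v|-n}[w])=\nu(L_vL^nL_wH)$. The Ces\`aro limit in $n$ is $\mu[v]\mu[w]$, so $\mu$ is ergodic. A correlation sequence splits uniquely into an almost periodic part, carried by the eigenfunctions of $T$ in $L^2(\mu)$, and a part whose modulus tends to zero in Ces\`aro mean. By \eqref{eq:spec}, the eigenvalues of $T$ thus form a finite group, of order $\ell$ say. The eigenfunctions span the indicators of a cyclic partition $X_j=T^jX_0$, $0\le j<\ell$. Since $\sum_{|w|=k}\|L_w\|$ is bounded in $k$, \eqref{eq:spec} gives
\[
\sum_{E,E'}\Big|\mu(E\cap E')-\ell\sum_j\mu(E\cap X_j)\mu(E'\cap X_j)\Big|\le C\kappa^n
\]
for cylinders as in Definition~\ref{def:mix}, with $I$ to the left of $I'$. The bound is uniform in the length of $I$. It therefore extends to every finite partition that is measurable with respect to the coordinates in $I$ and to its left. The set $X_0$ is measurable in this sense modulo null sets, being $T^\ell$-invariant. Replacing $E$ by $E\cap X_0$ proves (b), with $\mu_0=\ell\mu|_{X_0}$.

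It remains to prove the lower bound in (c). By \eqref{eq:F2} and $\nu(H)=1$, some $q=vq_0$ has $\nu(|q|^t)>0$. For $\phi\ge0$ we have $\nu(\phi)\ge\nu(L_{vg_j}\phi)$, so \eqref{eq:anchor} gives
\[
\phi(\omega_0)\le C_\eta\nu(\phi)+\eta\|\phi\|_\cH\qquad\text{for every }\eta>0 .
\]
Taking $\phi=L_wH$ and using \eqref{eq:Ehr}, we obtain the lower bound for $p=p_0$ and all $q\in Q$. It extends to $p=p_0v$ because $\mu[vw]\le\mu[w]$, and then to $V$ by linearity.
\end{proof}

The next lemma shows that a branch of the pressure is determined by its equilibrium state.

\begin{lemma}\label{lem:same}
Let $k,k'>0$, and let $K$ and $K'$ be minimal families with a gap at $(t_0/k,\psi_0)$ and at $(t_0/k',\psi_0)$ respectively. Suppose that the two pressures and the two equilibrium states coincide. Then $P_K(t/k,\psi)=P_{K'}(t/k',\psi)$ near $(t_0,\psi_0)$.
\end{lemma}

\begin{proof}
Combine the lower bound in Theorem~\ref{th:RPF}(c) for $K$ with the upper bound for $K'$. For $p\in V$, $q\in Q$ and $\eta>0$, this gives
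\[
|q(pw)|\le C_{p,q,\eta}\|K'_w\|^{k/k'}+\eta\|K_w\| ,
\]
an inequality in which the parameters no longer appear. A bound of the same form follows for $\|R_{v'}K_wR_v\|$. Take $(t,\psi)$ at which $K$ still has a gap, normalized so that $P_K(t/k,\psi)=0$, and let $Z_n$ and $Z_n'$ be the partition functions of the two families there. We apply \eqref{eq:two}, choosing first $N$ large and then $\eta$ small, and find $Z_{n+2N}\le\frac12Z_n+CZ_n'$. Since $1\le Z_n\le C$, the numbers $Z_n'$ cannot tend to zero. Thus $P_{K'}(t/k',\psi)\ge0$. The converse inequality follows by symmetry.
\end{proof}

\subsection{Extracting minimal families}

Let $K$ be any family. We call an ergodic measure $\mu$ \emph{simple} if $\lambda=\lambda(\|K\|,\mu)$ is finite and $\lambda(\vol_2(K),\mu)<2\lambda$.

\begin{lemma}\label{lem:anchor}
If $\mu$ is simple, then $K$ has an anchor such that
\[
\limsup_{n\to\infty}\frac1n\log|q_0(p_0x_0\cdots x_{n-1})|\ge\lambda
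\]
on a set of positive $\mu$-measure.
\end{lemma}

\begin{proof}
Write $K_{[i,j)}=K_{x_i\cdots x_{j-1}}$. We use Kingman's theorem and Lemma~\ref{lem:cross} with $j=1$. For almost every $x$, the operator $S_n=K_{[-n,0)}/\|K_{[-n,0)}\|$ is exponentially close to a rank-one operator $p_n\otimes q_n$ with $\|p_n\|=1$. Since $S_{n+1}=e^{o(n)}S_nK_{x_{-n-1}}$, the vector $p_{n+1}$ is exponentially close to $\pm p_n$. Hence there is a unit vector $p_x$ such that $S_n$ is exponentially close to an operator with range $\rr p_x$. In the same way, there is a unit functional $q_x$ such that $K_{[0,n)}/\|K_{[0,n)}\|$ is exponentially close to an operator of the form $p\otimes q_x$. The map $x\mapsto(p_x,q_x)$ can be chosen as a limit of functions taking finitely many values, so it is measurable and separably valued.

If $q_x(p_x)=0$, then $\limsup_n\frac1{2n}\log\|K_{[-n,n)}\|<\lambda$. But this sequence converges to $\lambda$ in measure. So $q_x(p_x)\ne0$ almost everywhere.

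By Egorov's theorem, there is a set $G$ of positive measure on which both approximations are uniform and $|q_x(p_x)|$ is bounded below. For $x\in G\cap T^{-n}G$, the two approximations apply to the same operator. They give, uniformly as $n\to\infty$,
\begin{equation}\label{eq:rank1}
K_{[0,n)}/\|K_{[0,n)}\|=\pm\,p_{T^nx}\otimes q_x+o(1).
\end{equation}
Let $(p_0,q_*)$ lie in the support of the law of $(p_x,q_x)$ on $G$. By \eqref{eq:rank1} and Poincar\'e recurrence, $p_0\otimes q_0$ is an anchor, where $q_0=q_*/q_*(p_0)$. Let $G'\subset G$ be the set where $(p_x,q_x)$ lies in a small neighborhood of $(p_0,q_*)$. For $x\in G'$ and all large return times $n$ to $G'$, \eqref{eq:rank1} gives $|q_0(K_{[0,n)}p_0)|\ge c\|K_{[0,n)}\|$ with $c>0$.
\end{proof}

\begin{proposition}\label{prop:finite}
To each simple measure $\mu$ one can associate a minimal family $K^\mu$ such that
\[
\lambda(\|K^\mu\|,\mu)=\lambda(\|K\|,\mu),\qquad\vol_m(K^\mu_w)\le\vol_m(K_w)\quad\text{for all }m,w .
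\]
Moreover, if $\Lambda>P(\vol_m(K)^{t/m},\psi)$ for some $m$, then the simple measures with
\begin{equation}\label{eq:high}
h_T(\mu)+t\lambda(\|K\|,\mu)+\int\psi\dd\mu>\Lambda
\end{equation}
give rise to only finitely many families $K^\mu$, up to isometry.
\end{proposition}

\begin{proof}
Take an anchor from Lemma~\ref{lem:anchor}. Equip $V$ with the seminorm $|p|=\sup\{q(p):q\in Q,\|q\|\le1\}$, divide by its kernel and complete. An operator that preserves $V$, and whose adjoint preserves $Q$, induces on this space an operator of no larger norm. This applies to $K_w$ and to $c_jK_{g_j}-p_0\otimes q_0$. The induced family $K^\mu$ is therefore minimal, after rescaling $p_0$ and $q_0$.

Let $|p|\le1$. By the Hahn--Banach and Goldstine theorems, the values of $p$ on any finite subset of $Q$ are approximated by those of a vector in the unit ball of $B$. This gives the inequality between the volumes. The equality of the exponents then follows from Lemma~\ref{lem:anchor}, since $|q_0(p_0w)|\le C\|K_w^\mu\|$.

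Consider now simple measures $\mu_i$, with anchors $p_i\otimes q_i$ and spaces $V_i,Q_i$. Write $i\to j$ if $q_j(p_iw)\ne0$ for some $w$. Applying the anchors to $p_iw$ and to $wq_j$, we see that $i\to j$ implies $p_j\in\overline{V_i}$ and $q_i\in\overline{Q_j}$. Conversely, $p_j\in\overline{V_i}$ implies $i\to j$. So the relation is transitive. If it holds in both directions, then $\overline{V_i}=\overline{V_j}$ and $\overline{Q_i}=\overline{Q_j}$, and the two minimal families are isometric.

Suppose that $\mu_1,\dots,\mu_J$ satisfy \eqref{eq:high} and give pairwise non-isometric families. We can number them so that $i\not\to j$ whenever $i<j$. The closed subspaces $U_j=\overline{V_1+\dots+V_j}$, with $U_0=0$, are invariant, and $q_j$ vanishes on $U_{j-1}$. Let $\varphi_j(w)$ be the norm of $K_w$ on $U_j/U_{j-1}$. Then $|q_j(p_jw)|\le C\varphi_j(w)$, so Lemma~\ref{lem:anchor} and \eqref{eq:VP} give $P(\varphi_j^t,\psi)>\Lambda$.

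Given $m$ distinct indices $j$, choose for each of them a unit vector in $U_j$ and a unit functional vanishing on $U_{j-1}$ that nearly realize $\varphi_j(w)$. The resulting $m\times m$ matrix is triangular, so the product of these $\varphi_j(w)$ is at most $\vol_m(K_w)$. For each $w$, at most $m-1$ indices can therefore satisfy
\begin{equation}\label{eq:exc}
\varphi_j(w)>\vol_m(K_w)^{1/m}.
\end{equation}
Fix $N$ with $\sum_{|w|=N}e^{\bp(w)}\vol_m(K_w)^{t/m}\le e^{N\Lambda}$. Since $\sum_{|w|=N}e^{\bp(w)}\varphi_j(w)^t>e^{N\Lambda}$, every index $j$ satisfies \eqref{eq:exc} for some word of length $N$. Hence $J\le(m-1)|\cA|^N$.
\end{proof}

\subsection{From H\"older cocycles to families of operators}

Let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values. For an ergodic measure, let $\lambda_j=\lim_n\frac1n\log\sigma_j(A^n)$ be the Lyapunov exponents of $A$, with $\lambda_{d+1}=-\infty$.

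\begin{proposition}\label{prop:lin}
Let $A:\cA^\zz\to M_d(\rr)$ satisfy $\|A(x)-A(x')\|\le C\rho^{3k}$ whenever $x_i=x_i'$ for $|i|<k$. There is a family $K$ such that $\lambda(\|K\|,\mu)=\lambda_1$ for every ergodic $\mu$. If $\lambda_1>-\infty$, then also
\[
\lambda(\vol_j(K),\mu)\le j\lambda_1+\tfrac13\max(\log\rho,\ \lambda_j-\lambda_1),\qquad 2\le j\le d+1 .
\]
\end{proposition}

\begin{proof}
Let $U$ be the space of Lipschitz functions on $X^-$ whose values are row vectors of length $d$. Let $B$ be the space of bounded operators $p:U\to\Lip(X^+)$, written $\xi\mapsto p[\xi]$. For a word $w$, put $A_w(u,y)=A^{|w|}(u.wy)$ and
\[
(K_wp)[\xi](y)=p\big[u\mapsto\xi(uw)A_w(u,y)\big](wy).
\]
The cocycle relation gives $K_{vw}=K_wK_v$. We can write $K_w=J_wM_{A_w}I_w$, where
\[
(I_wp)[\xi](y)=p[\xi](wy),\qquad(J_wp)[\xi]=p[\xi(\cdot\,w)],\qquad(M_Fp)[\xi](y)=p[\xi F(\cdot,y)](y).
\]
The operators $I_w$ and $J_w$ have norm at most one. The norm of $M_F$ is at most a constant times the Lipschitz norm of the map $y\mapsto F(\cdot,y)\in\Lip(X^-,M_d(\rr))$. Suppose that $\|F\|_\infty\le\varepsilon\le1$ and
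\[
\|F(u,y)-F(u',y')\|\le\dist(u,u')^3+\dist(y,y')^3 .
\]
Then the mixed second differences of $F$ are at most $4\min(\varepsilon,\dist(u,u')^3,\dist(y,y')^3)$, and so at most $4\varepsilon^{1/3}\dist(u,u')\dist(y,y')$. The first differences are handled in the same way, and we obtain
\begin{equation}\label{eq:mult}
\|M_F\|\le C\varepsilon^{1/3}.
\end{equation}

Fix $\mu$ and $\lambda'>\lambda_1$. For large $N$ there is a locally constant function $g\ge\frac1N\log\|A^N\|$ with $\int g\dd\mu<\lambda'$. Cutting $A^n$ into blocks of length $N$ and averaging over the $N$ possible offsets gives $\|A^n\|\le Ce^{S_ng}$. Let $w=x_0\cdots x_{n-1}$ and $\Gamma=e^{S_ng(x)}$. If $z,z'\in[w]$ agree on $[-l,n+l)$, a telescoping sum gives
\begin{equation}\label{eq:tele}
\|A^n(z)\|\le C\Gamma,\qquad\|A^n(z)-A^n(z')\|\le C\Gamma\rho^{3l}.
\end{equation}
Hence $\|K_w\|\le C\Gamma$ by \eqref{eq:mult}. On the other hand, testing $K_w$ on $p[\xi]=\xi(x^-)b$, with $b\in\rr^d$ and $\xi$ constant, gives $\|K_w\|\ge\|A^n(x)\|$. Therefore $\lambda(\|K\|,\mu)=\lambda_1$.

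Now let $w=x_0\cdots x_{3n-1}$ and $\Gamma=e^{S_{3n}g(x)}$. The operators $I_w$ and $J_w$ are within $C\rho^{3n}$ of the operators $I'$ and $J'$ given by
\[
(I'p)[\xi](y)=p[\xi](x^+),\qquad(J'p)[\xi]=p[\xi(x^-w)],
\]
where $\xi(x^-w)$ is viewed as a constant function. By \eqref{eq:tele}, the kernel $A_w$ is uniformly within $C\Gamma\rho^{3n}$ of
\[
F(u,y)=A^n\big(T^{2n}(x^-.wy)\big)\,A^n(T^nx)\,A^n(u.x^+).
\]
After division by $C\Gamma$, both kernels satisfy the H\"older bound required for \eqref{eq:mult}. Thus $\|K_w-J'M_FI'\|\le C\Gamma\rho^n$. Moreover $J'M_FI'=\iota\,A^n(T^nx)\,\pi$, where $\pi:B\to\rr^d$ applies $p[\,\cdot\,](x^+)$ to the rows of $u\mapsto A^n(u.x^+)$, and
\[
(\iota b)[\xi](y)=\xi(x^-w)A^n\big(T^{2n}(x^-.wy)\big)b .
\]
We have $\|\iota\|\,\|\pi\|\le C\Gamma e^{-S_ng(T^nx)}$. Approximating $A^n(T^nx)$ by a matrix of rank less than $j$ and using \eqref{eq:vol}, we find
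\[
\vol_j(K_w)\le C\Gamma^j\Big(\rho^n+\sigma_j(A^n(T^nx))\,e^{-S_ng(T^nx)}\Big).
\]
Take $\frac1{3n}\log$ of both sides, pass to the limit in measure, and let $\lambda'\downarrow\lambda_1$.
\end{proof}

\subsection{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first pass to the full shift. There is a Lipschitz retraction $r:\cA^\zz\to X$: send $x\notin X$ to a point of $X$ chosen once and for all in the smallest ball around $x$ that meets $X$. Write $X=\bigcap_nT^nO$ with $O$ clopen, and replace $A$ and $\psi$ by $1_O\cdot A\circ r$ and $\psi\circ r$. Invariant measures that are not carried by $X$ then have exponent $-\infty$. By Sinai's lemma \cite[Lemma 1.6]{Bowen}, $\psi$ is cohomologous to a H\"older function of $x^-$, which depends on $\psi$ in a bounded linear way. Taking $\rho$ close to one, we may thus assume that $\psi\in\Lip(X^-)$ and that Proposition~\ref{prop:lin} applies to all the exterior powers $\wedge^kA$. Let $K^{(k)}$ be the corresponding families.

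Put $P_0=P(t_0,\psi_0)$ and $m_k=\binom dk+1$. We have $\lambda(\wedge^kA,\mu)\le k\lambda(A,\mu)$. So Proposition~\ref{prop:lin} and \eqref{eq:VP} provide $\delta>0$ with
\begin{equation}\label{eq:ess}
P\big(\vol_{m_k}(K^{(k)})^{t_0/(km_k)},\psi_0\big)\le P_0-2\delta,\qquad1\le k\le d .
\end{equation}

Let $\mu$ be ergodic with $\lambda(A,\mu)>-\infty$, and let $k$ be the multiplicity of this exponent. The top exponent of $\wedge^kA$ is then $k\lambda(A,\mu)$, with multiplicity one. By Proposition~\ref{prop:lin}, $\mu$ is simple for $K^{(k)}$. Let $K^\mu$ be the minimal family given by Proposition~\ref{prop:finite}, and put $P^\mu(t,\psi)=P_{K^\mu}(t/k,\psi)$. By \eqref{eq:VP},
\begin{equation}\label{eq:sand}
h_T(\mu)+t\lambda(A,\mu)+\int\psi\dd\mu\le P^\mu(t,\psi)\le P(t,\psi)\qquad\text{for all }(t,\psi).
\end{equation}

By \eqref{eq:ess} and Proposition~\ref{prop:finite}, the ergodic measures whose free energy at $(t_0,\psi_0)$ exceeds $P_0-\delta$ yield only finitely many pairs $(k,K^\mu)$. For $(t,\psi)$ near $(t_0,\psi_0)$, the measures of nearly maximal free energy have uniformly bounded exponents. The ergodic ones therefore belong to the class just described. By \eqref{eq:sand}, $P$ is locally the maximum of finitely many functions $P^\mu$. By continuity, we can discard those with $P^\mu(t_0,\psi_0)<P_0$.

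Each remaining family has a gap at $(t_0/k,\psi_0)$, by \eqref{eq:ess}. By Theorem~\ref{th:RPF}, its pressure is analytic, and it has a unique equilibrium state, which is ergodic and exponentially mixing up to a period. This state is also an equilibrium state of \eqref{eq:fn}, because $\lambda(\|K^\mu\|,\cdot)\le k\lambda(A,\cdot)$, and equality must hold in this inequality at that state. Conversely, any ergodic equilibrium state $\mu$ of \eqref{eq:fn} is the equilibrium state of $K^\mu$, by \eqref{eq:sand}.

By Lemma~\ref{lem:same}, two families with the same equilibrium state have the same pressure near $(t_0,\psi_0)$. We keep one function $P_j$ for each state $\mu_j$. Finally, $P_j$ dominates the free energy of $\mu_j$, which is affine in $(t,\psi)$, and the two agree at $(t_0,\psi_0)$. This gives the formula for the derivative.
\end{proof}

\section{Matrix potentials in the non-additive formalism}\label{sec:lit}

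This section recalls what was known about \eqref{eq:fn}, in increasing order of generality, and where our tools come from.

\subsection{Asymptotically additive sequences}

If $A$ has positive entries, then $\log\|A^n\|$ is almost additive, and the analyticity questions belong to the classical theory \cite{Ruelle79}. For any asymptotically additive sequence, the theorem of \cite{Cuneo} produces an equivalent continuous potential, so the Lyapunov exponent is continuous in $\mu$. In general $\lambda(A,\cdot)$ is only upper semicontinuous, and no equivalent potential on $X$ exists. Theorem~\ref{th:RPF} provides a local substitute. Each branch $P_j$ is the logarithm of the leading eigenvalue of a Ruelle operator for an \emph{additive} potential, namely $\psi(ua)+\frac tk\log(\|pa\|/\|p\|)$, which lives on a projective extension of the shift.

\subsection{Locally constant cocycles}

When $A(x)$ depends only on $x_0$ and $\psi=0$, Feng and K\"aenm\"aki \cite{FK} bounded the number of ergodic equilibrium states by $d$, using block triangularization. For invertible matrices, Bochi and Morris \cite{BM} extended finiteness to products of powers of norms, and Morris \cite{Morris} proved that the totally ergodic states are Bernoulli. For invertible, strongly irreducible and proximal matrices, Guivarc'h and Le Page \cite{GL} established a spectral gap and the analyticity of the pressure; see Piraino \cite{Piraino} for the resulting mixing properties. Fraser \cite{Fraser} showed that Falconer's pressure is piecewise analytic for triangular matrices and asked whether this is always so.

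\subsection{H\"older cocycles}

For fiber-bunched cocycles, uniqueness of the equilibrium state was proved by Park \cite{Park} in the typical case, and by Butler and Park \cite{BP} in the irreducible two-dimensional case. Spectral and statistical results for typical fiber-bunched cocycles were obtained by Park and Piraino \cite{PP} and by Mohammadpour and Varandas \cite{MV}. All these works rely on holonomies. Without them, Cao, Pesin and Zhao \cite{CPZ} proved that the pressure depends continuously on the cocycle.

\subsection{Origin of the tools}

The operator $L$ and the use of the exterior square in Step~5 follow \cite{GL}, and Theorem~\ref{th:RPF} can be read as an infinite-dimensional and non-invertible version of their theorem. Step~4 is modeled on the purification of quantum trajectories \cite{BFPP}. Lemma~\ref{lem:cross} is the maximal-volume approximation of \cite{GT}. Lemma~\ref{lem:anchor} adapts Raghunathan's proof of the Oseledets theorem \cite{Rag}. Proposition~\ref{prop:finite} plays the role of the triangularization in \cite{FK}, and exterior powers are used to handle multiple exponents as in \cite{FS}. The space $B$ in Proposition~\ref{prop:lin} is a symbolic anisotropic space in the spirit of \cite{GoL}.

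\section{Consequences, an example and an open question}\label{sec:cons}

\subsection{Phase transitions}

\begin{corollary}\label{cor:pt}
Let $A$ be any H\"older cocycle as in Theorem~\ref{th:main}.
\begin{enumerate}
\item[(i)] $P$ is real-analytic near $(t,\psi)$ if and only if the equilibrium state at $(t,\psi)$ is unique.
\item[(ii)] The parameters with several equilibrium states form a closed set, which is locally contained in a finite union of analytic hypersurfaces.
\item[(iii)] Along any real-analytic curve in $(0,\infty)\times C^\alpha(X)$, the pressure is analytic outside a discrete set, and it extends analytically from each side at the exceptional points.
\end{enumerate}
\end{corollary}

\begin{proof}
Equilibrium states are tangent functionals, so differentiability implies uniqueness. Conversely, uniqueness means that $J=1$. This proves (i), and shows that the set in (ii) is closed. Near $(t_0,\psi_0)$, the function $P$ is analytic off the sets $\{P_i=P_j\}$, $i\ne j$. These are analytic hypersurfaces, because $\mu_i\ne\mu_j$ implies that $P_i-P_j$ has a nonzero derivative. For (iii), two analytic functions of one variable either coincide or meet at isolated points.
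\end{proof}

\subsection{Non-conformal repellers}

Let $\Lambda$ be a repeller of a $C^{1+\alpha}$ map $f$ of a $d$-dimensional manifold, that is, a compact, locally maximal invariant set on which $f$ is expanding. For $k\le s\le k+1\le d$, the singular value function is
\[
\varphi^s(M)=\|\wedge^kM\|^{k+1-s}\,\|\wedge^{k+1}M\|^{s-k}.
\]
Falconer's pressure $P_\Lambda(s)$ is the pressure of the sequence $\log\varphi^s((Df^n)^{-1})$ on $\Lambda$ \cite{Falconer}. At its zero, the equilibrium states are the invariant measures of maximal Lyapunov dimension.

\begin{corollary}\label{cor:rep}
The points at which $P_\Lambda$ is not analytic do not accumulate within $(0,1]$, nor within $[d-1,d)$. If $s$ lies in one of these intervals, or if $s\in(0,d)$ is rational, then there are finitely many ergodic equilibrium states, and each has exponential decay of correlations for H\"older observables, up to a period. For $d=2$, both conclusions hold on all of $(0,2)$.
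\end{corollary}

\begin{proof}
A Markov partition gives a H\"older, finite-to-one coding of $\Lambda$ by a subshift of finite type. Invariant measures lift with the same entropy and the same exponents. Let $A$ be the inverse transpose of $Df$, written in H\"older orthonormal frames over the subshift. For $s\le1$ we have $\varphi^s(A^n)=\|A^n\|^s$. For $s\ge d-1$,
\[
\log\varphi^s(A^n)=(d-s)\log\|\wedge^{d-1}A^n\|+(s-d+1)S_n\log|\det A| .
\]
If $s=k+a/b$ with $0\le a<b$, then $\varphi^s(A^n)^b$ is the norm of $(\wedge^kA^n)^{\otimes(b-a)}\otimes(\wedge^{k+1}A^n)^{\otimes a}$. In each case the sequence has the form \eqref{eq:fn}, and Theorem~\ref{th:main} and Corollary~\ref{cor:pt} apply.
\end{proof}

The same proof applies to affine iterated function systems.

\subsection{The maximum and the period are needed}\label{sec:example}

Let $X$ be a full shift, and let $Y\subsetneq X$ be any nonempty subshift of finite type. Choose a clopen set $O$ such that $Y$ consists of the orbits that avoid $O$. Put
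\[
\phi=\sum_{j\in\zz}2^{-|j|}1_O\circ T^j,\qquad W=\frac52-\frac32\,\frac{1_O}{\phi},\qquad A=\begin{pmatrix}W&-1\\1&0\end{pmatrix},
\]
where $W=\frac52$ outside $O$. Since $\phi\ge1$ on $O$, this is a H\"older cocycle with values in $SL(2,\rr)$. On $Y$ it is constant, with leading eigenvalue $2$.

A direct computation gives $\phi\circ T+\phi\circ T^{-1}=W\phi$. The vector $b=(\phi,\phi\circ T^{-1})$ therefore satisfies $A(x)b(x)=b(Tx)$. It is bounded, and its norm is at least one on $O$. So an ergodic measure that charges $O$ has a zero exponent, and both exponents vanish since $\det A=1$. It follows that
\[
\lambda(A,\mu)=\mu(Y)\log2,\qquad P(t,0)=\max\big(\log|\cA|,\ h_{\rm top}(Y)+t\log2\big).
\]
There is a phase transition at a positive value of $t$, beyond which the equilibrium states are the measures of maximal entropy of $Y$. Taking for $Y$ a finite union of periodic orbits, we can prescribe the number $J$ and the periods. In particular, $J$ admits no bound in terms of $d$, in contrast with \cite{FK}. For a different construction of cocycles with isolated exponents, see \cite{Bochi}.

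\subsection{An open question about several weights}

Our proof uses the linear structure of a single norm. It does not treat $t_1\log\|A_1^n\|+t_2\log\|A_2^n\|$ when $t_1/t_2$ is irrational, and it gives no analyticity in this ratio. For this reason Corollary~\ref{cor:rep} says nothing about the regularity of $P_\Lambda$ on $(1,d-1)$ when $d\ge3$.

\medskip
\noindent\textbf{Open question:} For H\"older cocycles $A_1,\dots,A_r$, is the pressure of $\sum_it_i\log\|A_i^n\|$ locally a maximum of finitely many analytic functions of $(t_1,\dots,t_r)\in(0,\infty)^r$?
\medskip

Theorem~\ref{th:main} also leaves out the endpoint $t=0$, so it does not exclude that phase transitions accumulate there.

\end{document}
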